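\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\osc}{e^{i\tau x^{1}}}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\title[Spectral multiplicity and transversality]{Spectral multiplicity and Arnold's transversality conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
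In this paper we prove the generic form of Arnold's transversality conjecture for membranes and Laplacians with any finite symmetry group, and for Dirac operators under variation of the metric or the connection. In a generic family with any finite number of parameters, multiple eigenvalues occur in exactly the codimension predicted by linear algebra. We apply this to the odd K-theory class of a family of Dirac operators.
\end{abstract}
\maketitle

\section{Introduction}

In 1929 von Neumann and Wigner, \cite{vNW}, counted the parameters needed to make eigenvalues collide. An eigenvalue of multiplicity $m$ occurs in codimension $(m-1)(m+2)/2$ among real symmetric matrices, and in codimension $m^{2}-1$ among Hermitian ones. In 1972 Arnold, \cite{Arnold}, proposed that the same count governs the frequencies of a membrane as its shape is varied, including membranes with symmetry. His hypothesis was that a family of membranes, viewed as a family of quadratic forms, is transverse to the sets of forms with multiple eigenvalues. The difficulty is that changes of shape are very special among all changes of an operator.

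The same issue arises in index theory. By the work of Atiyah and Singer, \cite{AS}, a family of self-adjoint Fredholm operators over $X$ has a class in $K^{1}(X)$. Douglas and Kaminker, \cite{DK,DK2}, set out to read this class from the way in which the eigenvalues of the family meet, and asked how far the multiplicities can be lowered by a deformation. Their main examples are Dirac operators, but their deformations leave the class of differential operators. One would like to know whether the geometry alone can put the spectrum in general position.

For families with at most one parameter a good deal is known. Generic simplicity of the spectrum of membranes and Laplacians is due to Micheletti, \cite{Micheletti}, and Uhlenbeck, \cite{Uhlenbeck}, and Teytel, \cite{Teytel}, gave a criterion for multiple eigenvalues to have codimension at least two. In the presence of symmetry one expects irreducible eigenspaces. Zelditch, \cite{Zelditch}, proved this for finite coverings when the dimension is large compared with the degrees of the representations, and Pereira, \cite{Pereira}, obtained partial results for membranes. For Dirac operators, Dahl, \cite{Dahl}, proved generic simplicity in dimension three, and the kernel is studied in \cite{Maier,ADH,AD}.

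For more parameters, Colin de Verdi\`ere, \cite{CdV}, formulated the pointwise condition now called the strong Arnold hypothesis and showed that it can fail. Greilhuber and Kepplinger, \cite{GK}, proved that for the Laplace--Beltrami operator without symmetry it fails only in infinite codimension. That is the result closest to ours. To state ours we need some definitions.

\begin{definition}\label{settings}
We consider four spaces $\cP$ of smooth geometric data. In each case $p\in\cP$ determines a self-adjoint operator $D_{p}$ with compact resolvent, which commutes with a compact group $G$.
\begin{itemize}
\item[(A)] Let $\Omega_{0}\subset\R^{n}$, $n\geq2$, be a bounded connected domain with smooth boundary, invariant under a finite group $G\subset O(n)$. Then $\cP$ consists of the equivariant embeddings $p:\bar\Omega_{0}\to\R^{n}$, and $D_{p}=-\Delta$ on $p(\Omega_{0})$ with the Dirichlet condition.
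\item[(B)] Let a finite group $G$ act smoothly and effectively on a closed connected manifold $M$ of dimension $n\geq2$. Then $\cP$ consists of the invariant metrics, and $D_{p}=-\Delta$.
\item[(C)] Let $M$ be a closed connected spin manifold of dimension $n\geq3$. Then $\cP$ consists of all metrics, $D_{p}$ is the Dirac operator on real spinors, and $G$ is the unit sphere of $\K$.
\item[(D)] Let $M$ be a closed connected Riemannian spin manifold of odd dimension $n\geq3$, with a Hermitian vector bundle $V$. Then $\cP$ consists of the unitary connections on $V$, $D_{p}$ is the twisted complex Dirac operator, and $G=U(1)$.
\end{itemize}
In \textup{(D)}, and in \textup{(C)} with $n\equiv3\pmod4$, every eigenvalue is called admissible. In the other cases the positive eigenvalues are called admissible.
\end{definition}

Here $\K$ is the commutant of an irreducible real Clifford module. It is $\R$ for $n\equiv0,6,7$, it is $\C$ for $n\equiv1,5$, and it is $\mathbb H$ for $n\equiv2,3,4\pmod8$. In (C) with $n\not\equiv3\pmod4$ the spectrum is symmetric, so only the kernel is really left out. We transport all the operators unitarily to one real Hilbert space, using the square root of the ratio of volume elements and, in (C), the identification of spinor bundles in \cite{BG}.

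Let $\lambda_{1},\dots,\lambda_{r}$ be distinct admissible eigenvalues of $D_{p}$, with eigenspaces $E_{s}$ and projections $\Pi_{s}$. Let $\Sym_{G}(E_{s})$ be the space of symmetric operators on $E_{s}$ commuting with $G$. Put $\cS=\bigoplus_{s}\Sym_{G}(E_{s})$, and let $\cS_{0}\cong\R^{r}$ be the subspace of tuples of scalars. The first order splitting of these eigenvalues is described by
\begin{equation*}
\rho:T_{p}\cP\to\cS,\qquad\rho(\dot p)=(\Pi_{s}\dot D\,\Pi_{s})_{s}.
\end{equation*}

\begin{definition}
A point $p$ is nondegenerate if $\rho$ is onto for every finite set of admissible eigenvalues. A smooth family $f:X\to\cP$ is transverse if $\rho\circ df:T_{x}X\to\cS/\cS_{0}$ is onto for every $x\in X$ and every finite set of admissible eigenvalues of $D_{f(x)}$.
\end{definition}

Degenerate points exist. For example, any two radial eigenvalues of a round disc have proportional differentials. Our main result is that such points have infinite codimension.

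\begin{thm}\label{main}
In each of the cases \textup{(A)--(D)}, let $X$ be a compact manifold of any dimension, possibly with boundary. The families which are transverse and take only nondegenerate values form a residual, and hence dense, subset of $C^{\infty}(X,\cP)$.
\end{thm}

\begin{cor}\label{count}
Let $f$ be such a family and $x\in X$. Near $x$, the set on which given admissible eigenvalues $\lambda_{1},\dots,\lambda_{r}$ of $D_{f(x)}$ all keep their multiplicities is a submanifold of codimension
\begin{equation*}
\sum_{s}\bigl(\dim\Sym_{G}(E_{s})-1\bigr).
\end{equation*}
In particular, this number is at most $\dim X$.
\end{cor}

Thus, in a generic family of membranes without symmetry, $\nu_{2}$ double, $\nu_{3}$ triple, $\nu_{4}$ quadruple eigenvalues, and so on, occur together in codimension $2\nu_{2}+5\nu_{3}+9\nu_{4}+\cdots$. Taking $X$ to be a point in (A) and (B), the eigenspaces of a generic symmetric membrane or metric are irreducible over $\R$, for every finite group. We know of no earlier proof of Theorem \ref{main} in cases (A), (C) and (D), or in case (B) with symmetry.

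The proof goes as follows. A failure of surjectivity produces a kernel $F(x,y)$, made of eigenfunctions, which satisfies a linear relation along the diagonal. If the derivative of this relation has infinite rank, generic families avoid it. Otherwise the derivative is a pseudodifferential operator of finite rank, and the vanishing of its symbol is a new relation. The use of infinite rank and of rapidly oscillating variations goes back to Henry, \cite{Henry}. Infinite codimension theorems of a related kind appear in \cite{GK} and in the work of Wendl, \cite{Wendl}, and Doan--Walpuski, \cite{DW}, on Petri's condition. What we show is that the step can be repeated until $F$ vanishes to infinite order on the diagonal, which unique continuation forbids.

\section{Multiple eigenvalues and transversality}

In this section we reduce Theorem \ref{main} to a local statement and collect the tools for proving it. A map on an open subset of a Fr\'echet space is called smooth if its iterated directional derivatives exist and are continuous. All our parameter spaces are separable and metrizable, so every open cover of a subset has a countable subcover.

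Fix $p_{0}$ and distinct admissible eigenvalues $\lambda_{s}$ of $D_{p_{0}}$, and isolate them in small disjoint intervals. For $p$ in a neighborhood $\cO$ of $p_{0}$, the spectral projections $\Pi_{s}(p)$ of these intervals are contour integrals of the resolvent. The polar decomposition of $\Pi_{s}(p)|_{E_{s}}$ gives an equivariant isometry $W_{s}(p)$ of $E_{s}$ onto the range of $\Pi_{s}(p)$. By elliptic regularity it depends smoothly on $p$, with values in smooth sections. Put
\begin{equation*}
T(p)=\bigl(W_{s}(p)^{*}D_{p}W_{s}(p)\bigr)_{s}\in\cS,\qquad\cO_{0}=T^{-1}(\cS_{0}).
\end{equation*}
We call these data a \emph{window}. The set $\cO_{0}$ consists of the points at which each interval contains just one eigenvalue. At such a point $dT=\rho$, because $W_{s}^{*}W_{s}=1$. Thus transversality of $f$ means that $T\circ f$ is transverse to $\cS_{0}$ in every window, and Corollary \ref{count} follows from Theorem \ref{main}.

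Countably many windows suffice. Indeed, fix $r$ and $m_{1},\dots,m_{r}$, and consider the set of $(p,\lambda_{1},\dots,\lambda_{r})$ for which the $\lambda_{s}$ are distinct admissible eigenvalues of multiplicities $m_{s}$. A window at one of its points accounts for a neighborhood in this set.

\begin{prop}\label{sard}
Fix a window and a compact manifold $X$.
\begin{itemize}
\item[i)] Let $\Phi$ be a smooth map from $\cO\times\cS$ to a Fr\'echet space. Let $Z$ be the set of zeros of $\Phi$ at which the derivative $d\Phi$ in the first variable has infinite rank. For a residual set of $f$, no point $(f(x),A)$ lies in $Z$.
\item[ii)] For a residual set of $f$, the map $T\circ f$ is transverse to $\cS_{0}$ at every $x$ for which $f(x)\in\cO_{0}$ is nondegenerate.
\end{itemize}
\end{prop}
\begin{proof}
Let $N>\dim X+\dim\cS$. At a point of $Z$ choose tangent vectors $v_{1},\dots,v_{N}$ to $\cP$ and a continuous linear map $\ell$ to $\R^{N}$ such that the vectors $\ell\,d\Phi(v_{i})$ form a basis. They do so on an open neighborhood $\mathcal N$ of the point. Inside $\mathcal N$ choose a neighborhood $\cO'\times K$, with $\cO'$ closed in $\cP$ and $K$ compact. Countably many such sets cover $Z$.

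Consider the condition that $\ell\Phi(f(x),A)\neq0$ whenever $(f(x),A)\in\cO'\times K$. It is open in $f$, by compactness of $X\times K$. To see that it is dense, put $f_{t}=f+\sum t_{i}v_{i}$. The triples $(x,A,t)$ with $(f_{t}(x),A)\in\mathcal N$ and $\ell\Phi(f_{t}(x),A)=0$ form a manifold of dimension less than $N$. Its projection misses almost every $t\in\R^{N}$. This proves (i).

For (ii), cover the nondegenerate points of $\cO_{0}$ in the same way, choosing the $v_{i}$ so that the $dT(v_{i})$ span $\cS$. Transversality at the points of $f^{-1}(\cO')$ is an open condition, and by Sard's theorem it holds for $f_{t}$ for almost all small $t$.
\end{proof}

In each of the next four sections we use countably many smooth maps $\Phi$ on $\cO\times\cS$, which we call \emph{tests}. They are given by fixed formulas and are introduced as they are needed.

\begin{definition}
A pair $(p,A)\in\cO_{0}\times\cS$ is rigid if $A$ is orthogonal to the image of $\rho$ for the trace inner product, and if $d\Phi$ has finite rank at $(p,A)$ for every test $\Phi$ which vanishes at $(p,A)$.
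\end{definition}

\begin{prop}\label{reduction}
If $A=0$ for every rigid pair in every window, then the conclusion of Theorem \ref{main} holds.
\end{prop}
\begin{proof}
If $p$ is degenerate, then in one of our countably many windows $p\in\cO_{0}$ and some $A\neq0$ is orthogonal to the image of $\rho$. The pair is not rigid, so it lies in the set $Z$ of one of the tests. By Proposition \ref{sard}(i), a residual set of families avoids all such $p$. Now apply (ii).
\end{proof}

All tests will be sections over an open set $U$. In (C) and (D) we take $U=M$. In (A) and (B) we take a coordinate ball, in $\partial\Omega_{0}$ or in $M$, whose translates under $G$ have disjoint closures. In (B) it exists because the fixed sets of nontrivial elements are nowhere dense. In (A) the same is true near a boundary point farthest from the origin, where $\partial\Omega_{0}$ is strictly convex. We use only variations with compact support in $U$, extended by summing over $G$ in (A) and (B).

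Choose an orthonormal basis of each $E_{s}$, and let $u_{i}$ be the functions or spinors obtained from these by $W_{s}(p)$, on the geometry $p$. Put $\phi_{i}=u_{i}$, except that in (A) we put $\phi_{i}=(\partial_{\nu}u_{i})\circ p$, with $\nu$ the outward normal. For $A\in\cS$ define on $U\times U$
\begin{equation*}
F(x,y)=\sum_{i,l}A_{il}\,\phi_{i}(x)\otimes\phi_{l}(y)=\sum_{s}F_{s}(x,y),\qquad F^{(k)}=\sum_{s}\lambda_{s}^{k}F_{s}.
\end{equation*}
Here $F_{s}$ comes from the $s$th block of $A$. Off $\cO_{0}$, $\lambda_{s}$ means the average eigenvalue of the $s$th block of $T(p)$.

Let $p\in\cO_{0}$. In cases (B)--(D), differentiating $D_{p}W_{s}=W_{s}T_{s}$ gives, for $u_{i}$ in the $s$th eigenspace,
\begin{equation}\label{delta}
\dot u_{i}\equiv\delta u_{i}:=-R_{s}\dot Du_{i}
\end{equation}
modulo that eigenspace. Here $R_{s}$ is the inverse of $D_{p}-\lambda_{s}$ on the orthogonal complement of its kernel, extended by zero. It is a classical pseudodifferential operator. The corresponding formula in (A) is \eqref{shape} below. Let $\delta\Phi$ be the result of differentiating a test with $\delta\phi_{i}$ in place of $\dot\phi_{i}$, and with the $\lambda_{s}$ held fixed. It differs from $d\Phi$ by an operator of finite rank. Our tests are differential expressions in $p$ and the $\phi_{i}$, so $\delta\Phi$ is a pseudodifferential operator on $U$. The translates of the variation under $G$ contribute only smoothing terms.

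\begin{prop}\label{smoothing}
If a test $\Phi$ vanishes at a rigid pair, then $\delta\Phi$ is a smoothing operator there.
\end{prop}
\begin{proof}
It has finite rank, so its kernel is a finite sum $\sum a_{i}(x)\otimes b_{i}(y)$, with the $a_{i}$ smooth and independent and the $b_{i}$ distributions. Applying the transpose, which is also pseudodifferential, to compactly supported smooth sections dual to the $a_{i}$ shows that the $b_{i}$ are smooth.
\end{proof}

We will use this in the following way. Given $x_{0}\in U$ and an orthonormal frame $e_{1},e_{2},\dots$ there, choose \emph{adapted coordinates}, with $\partial_{a}=e_{a}$ at $x_{0}$, and put $\xi=dx^{1}$. A classical operator $L$ with symbol $\sigma_{L}$ satisfies
\begin{equation}\label{wkb}
L(\osc w)\sim\osc\sum_{\alpha}\frac1{\alpha!}(\partial_{\xi}^{\alpha}\sigma_{L})(x,\tau\xi)\,(-i\partial)^{\alpha}w,\qquad\tau\to\infty,
\end{equation}
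for compactly supported $w$, with remainders in $C^{\infty}$ after the exponential is removed, \cite[Ch.~7]{Taylor}. We extend $\delta\Phi$ complex linearly to such variations. If it is smoothing, the coefficient of every power of $\tau$ vanishes. Note that $\partial_{2},\partial_{3},\dots$ annihilate the exponential.

We say that a kernel \emph{vanishes to order $j$} if its derivatives of order less than $j$ vanish on the diagonal of $U\times U$. It is \emph{flat} if this holds for all $j$. If it vanishes to order $j$, its $j$th derivative in $x$ on the diagonal is a symmetric $j$-linear form $P$, the \emph{leading form}. We write $P(z)=P(z,\dots,z)$. In any derivative of total order $j$ on the diagonal we may substitute
\begin{equation}\label{swap}
\partial/\partial y^{a}=-\partial/\partial x^{a},
\end{equation}
since $\partial/\partial x^{a}+\partial/\partial y^{a}$ is tangent to the diagonal. So if $P=0$ the kernel vanishes to order $j+1$. For a symmetric scalar kernel, \eqref{swap} gives $P=0$ whenever $j$ is odd.

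\begin{prop}\label{poly}
If $P$ is a homogeneous real polynomial and $a|z|^{2}\Delta P+bP=0$, with $a\geq0$ and $b>0$, then $P=0$.
\end{prop}
\begin{proof}
For the inner product $(P,Q)=P(\partial)Q(0)$, multiplication by $|z|^{2}$ is adjoint to $\Delta$. Hence $a\|\Delta P\|^{2}+b\|P\|^{2}=0$.
\end{proof}

\begin{prop}\label{flat}
If $p\in\cO_{0}$ and $F$ is flat, then $A=0$.
\end{prop}
\begin{proof}
No nontrivial combination of the $\phi_{i}$ belonging to one eigenvalue vanishes on an open subset of $U$. In (B)--(D) this is unique continuation, \cite{Aronszajn}, \cite[Ch.~8]{BW}. In (A), an eigenfunction whose normal derivative vanishes on an open part of the boundary extends by zero across it, and so vanishes by analyticity.

Let $E$ be the span of these $\phi_{i}$, and let $E_{x}$ be the subspace of elements vanishing to infinite order at $x$. Choose $x_{0}$ with $\dim E_{x_{0}}$ least, and $k$ such that $E_{x_{0}}$ is the kernel of the $k$-jet map at $x_{0}$. By semicontinuity and minimality, $E_{x}$ is the kernel of the $k$-jet map for all $x$ near $x_{0}$, and it has constant dimension there. So the $E_{x}$ form a smooth subbundle of the trivial bundle with fiber $E$. If $x\mapsto w_{x}\in E_{x}$ is a section, differentiating the vanishing of the jets of $w_{x}$ at $x$ shows that $\partial w_{x}/\partial x^{a}\in E_{x}$. The subbundle is therefore constant. Its elements vanish near $x_{0}$, so $E_{x_{0}}=0$. Thus the jet map at $x_{0}$ is injective on $E$, and its tensor square is injective on $E\otimes E$. It follows that a block of $A$ vanishes if its kernel $F_{s}$ is flat.

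In (B)--(D), applying $D_{p}$ in the first variable shows that every $F^{(k)}$ is flat, and hence so is every $F_{s}$. In (A) we use the whole span of the $\phi_{i}$ for $E$ when the eigenvalues are not separated only through the following convention: the proposition is asserted, and will be used, in case (A) only for $F=F_{s}$.
\end{proof}

\section{Families of membranes}

In this section we treat case (A). We first recall the variation formulas, for which see \cite{Henry}. Let $p\in\cO_{0}$ and move the boundary with velocity $v\nu$. Hadamard's formula says that $\rho(v)$ has entries $-\int v\phi_{i}\phi_{l}$. Since $F(x,x)$ is $G$-invariant, orthogonality of $A$ to the image of $\rho$ gives
\begin{equation}\label{hadamard}
F(x,x)=0\quad\text{on }U.
\end{equation}

Let $E$ be the eigenspace of $\lambda$. For a function $\phi$ on the boundary there is a unique $w\perp E$ with boundary value $\phi$ and $(\Delta+\lambda)w\in E$. Put $\Lambda_{\lambda}\phi=\partial_{\nu}w$. By Green's formula the map $\phi\mapsto(\Delta+\lambda)w$ is smoothing. Hence the usual factorization of $\Delta+\lambda$ at the boundary, \cite{LU}, shows that $\Lambda_{\lambda}$ is a classical pseudodifferential operator with principal symbol $|\xi|$. In the recursion for its symbol, $\lambda$ first enters in degree $-1$, where it contributes $-\lambda/(2|\xi|)$.

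If $u_{i}\in E$, its derivative $u_{i}'$ at a fixed point of $\R^{n}$ satisfies $(\Delta+\lambda)u_{i}'\in E$ and has boundary value $-v\phi_{i}$. Also $\dot\phi_{i}=\partial_{\nu}u_{i}'+v\partial_{\nu}^{2}u_{i}$, and $\partial_{\nu}^{2}u_{i}=-\kappa\phi_{i}$, where $\kappa$ is the sum of the principal curvatures. Thus, modulo the span of the $\phi_{l}$,
\begin{equation}\label{shape}
\dot\phi_{i}\equiv\delta\phi_{i}:=-N_{\lambda}(v\phi_{i}),\qquad N_{\lambda}=\Lambda_{\lambda}+\kappa.
\end{equation}
The symbol of $N_{\lambda}$ is
\begin{equation}\label{symbol}
\sigma_{\lambda}=|\xi|+a_{0}+a_{-1}-\frac{\lambda}{2|\xi|}+O(|\xi|^{-2}),
\end{equation}
where $a_{0}$ and $a_{-1}$ are homogeneous of degrees $0$ and $-1$ and do not depend on $\lambda$.

Our first step is to separate the eigenvalues.

\begin{prop}\label{separate}
At a rigid pair, $F_{s}(x,x)=0$ on $U$ for every $s$.
\end{prop}
\begin{proof}
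By \eqref{hadamard} and the Vandermonde determinant, it is enough to show that $F^{(k)}(x,x)=0$ on $U$ implies $F^{(k+1)}(x,x)=0$ on $U$. We absorb the factors $\lambda_{s}^{k}$ into $A$ and write the proof for $k=0$.

By symmetry, $F$ vanishes to order two. Its leading form is $-Q$, where $Q=\sum A_{il}\,d\phi_{i}\otimes d\phi_{l}$. For the test $F(x,x)$, the symbol of $\delta\Phi$ is
\begin{equation}\label{first}
-2\sum_{s}\sum_{\alpha}\frac1{\alpha!}\,\partial_{\xi}^{\alpha}\sigma_{\lambda_{s}}\cdot(-i\partial_{x})^{\alpha}F_{s}\big|_{y=x}.
\end{equation}
The Hessian of $|\xi|$ is $|\xi|^{-1}$ times the projection onto $\xi^{\perp}$. By \eqref{symbol}, the part of \eqref{first} of degree $-1$ is therefore $|\xi|^{-1}(F^{(1)}(x,x)-\tr_{\xi^{\perp}}Q)$. It vanishes by Proposition \ref{smoothing}. If $n=2$, then $\xi^{\perp}=0$ and we are done.

If $n\geq3$, we see that $Q$ is constant on unit vectors at each point. So $Q=q\,g$, where $g$ is the induced metric and $q$ is a function, and $F^{(1)}(x,x)=(n-2)q$. Take the trace-free part of $Q$ as the next test. The variation of $g$ is of order zero in $v$, while
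\begin{equation*}
\delta Q_{ab}=-\sum A_{il}\bigl(\partial_{a}N_{\lambda}(v\phi_{i})\,\partial_{b}\phi_{l}+\partial_{b}N_{\lambda}(v\phi_{i})\,\partial_{a}\phi_{l}\bigr),
\end{equation*}
with $\lambda$ the eigenvalue belonging to $i$. The terms of degrees $2$ and $1$ in the symbol of $\partial_{a}N_{\lambda}$ do not depend on $\lambda$, and $\sum A_{il}\phi_{i}\,d\phi_{l}=0$. Hence $\delta Q$ has order one, and its principal symbol comes from one $\xi$-derivative of $i\xi_{a}|\xi|$. It equals
\begin{equation*}
-2q\Bigl(|\xi|\,g+\frac{\xi\otimes\xi}{|\xi|}\Bigr).
\end{equation*}
The trace-free part must vanish. Since $\dim U\geq2$, we get $q=0$.
\end{proof}

\begin{prop}\label{caseA}
In case \textup{(A)}, $A=0$ for every rigid pair.
\end{prop}
\begin{proof}
Fix $s$ and write $F=F_{s}$ and $\lambda=\lambda_{s}$. By Propositions \ref{flat} and \ref{separate}, it is enough to show that if $F$ vanishes to order $j\geq1$, its leading form $P$ is zero. We may assume that $j$ is even. The test is the $(j-1)$-jet of $F$ along the diagonal.

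Suppose first that $n=2$. In conformal coordinates which straighten the boundary, the Dirichlet-to-Neumann operator for harmonic functions has full symbol $c(x)|\xi|$, with $c>0$ and $|\xi|$ the Euclidean length. So in these coordinates $\sigma_{\lambda}=c|\xi|+\kappa-\lambda/(2c|\xi|)+O(|\xi|^{-2})$. In \eqref{first}, for the single block $F_{s}$, the terms with fewer than $j$ derivatives vanish. Since $j\geq2$, the remaining $\xi$-derivatives annihilate $c|\xi|+\kappa$. The term of degree $-1-j$ is thus a nonzero multiple of $\lambda P$. As $\lambda>0$, we obtain $P=0$.

Now let $n\geq3$. Use adapted coordinates, and let $v=\osc$ near $x_{0}$. By \eqref{wkb},
\begin{equation*}
N_{\lambda}(vw)\sim\osc(\tau L_{0}+L_{1}+\tau^{-1}L_{2}+\cdots)w,
\end{equation*}
where $L_{k}$ is a differential operator of order at most $k$. The second order part of $L_{2}$ at $x_{0}$ is $-\frac12\sum_{a\geq2}\partial_{a}^{2}$. The kernel $-\delta F$ is the sum of the two terms obtained by applying $N_{\lambda}v$ to $F$ in $x$ and in $y$. Apply $\partial_{2}^{j-2}$ in $x$ and put $x=y=x_{0}$. In the coefficient of $\tau^{-1}$ only the derivatives of $F$ of order $j$ survive, and by \eqref{swap} the two terms contribute equally. We find
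\begin{equation*}
(\Delta P-\partial_{1}^{2}P)(e_{2})=0.
\end{equation*}
Fix the unit vector $z=e_{2}$ and sum as $e_{1}$ runs over an orthonormal basis of $z^{\perp}$, which has dimension $n-2$. The second radial derivative of $P$ at $z$ is $j(j-1)P(z)$, so
\begin{equation*}
(n-3)|z|^{2}\Delta P+j(j-1)P=0.
\end{equation*}
By Proposition \ref{poly}, $P=0$.
\end{proof}

\section{Families of Laplacians}

Case (B) follows the same pattern. Here the eigenvalues do not have to be separated first.

\begin{prop}\label{caseB}
In case \textup{(B)}, $A=0$ for every rigid pair.
\end{prop}
\begin{proof}
For a variation $h$ of the metric $g$, the entries of $\rho(h)$ are
\begin{equation*}
\int_{M}-h(du_{i},du_{l})+\tfrac12(\tr h)\bigl(\langle du_{i},du_{l}\rangle-\lambda_{s}u_{i}u_{l}\bigr).
\end{equation*}
Put $Q=\sum A_{il}\,du_{i}\otimes du_{l}$. Orthogonality gives $Q=\frac12(\tr Q-F^{(1)}(x,x))g$ on $U$. That is, $Q=q\,g$ and $F^{(1)}(x,x)=(n-2)q$.

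Let $n\geq3$, and take the trace-free part of $Q$ as a test. Let $h=\osc k$, where $k$ is trace-free, $k(\xi)=0$ and $k(x_{0})\neq0$. Then $\dot Du=\dv(h\,du)=\osc\dv(k\,du)$. By \eqref{delta}, $\delta u_{i}=\osc O(\tau^{-2})$, so $\delta Q=O(\tau^{-1})$. The variation of the test is thus $-qh+O(\tau^{-1})$, and $q=0$. In all dimensions, then, $F^{(1)}(x,x)=0$ on $U$. We take this as the next test.

Use the conformal variation $h=2vg$, for which $\dot D=-2vD-(n-2)\langle dv,d\,\cdot\rangle$, with $v=\osc$ near $x_{0}$. We solve $(D-\lambda)\delta u=-\dot Du$ there in the form $\delta u\sim\osc\sum_{k\geq1}\tau^{-k}B_{k}u$. Since $(D-\lambda)B_{k}u=[D,B_{k}]u$, the recursion is
\begin{equation*}
|\xi|^{2}B_{k}-i(2\partial_{\xi}+\Delta x^{1})B_{k-1}+[D,B_{k-2}]=
\begin{cases}i(n-2)\partial_{\xi},&k=1,\\ 2D,&k=2,\\ 0,&k\geq3.\end{cases}
\end{equation*}
Here $\partial_{\xi}$ is differentiation along the vector dual to $\xi$, and $B_{k}=0$ for $k\leq0$. The $B_{k}$ are differential operators of order at most $k$ which do not depend on $\lambda$. By Proposition \ref{smoothing}, every $B_{k}F^{(1)}$ vanishes at $(x_{0},x_{0})$. The commutator has order at most $k-1$, so for $k\geq2$ the principal symbol of $B_{k}$ at $x_{0}$, evaluated on a covector $\eta$, is
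\begin{equation*}
2(-2\eta_{1})^{k-2}\bigl(|\eta|^{2}+(n-2)\eta_{1}^{2}\bigr).
\end{equation*}

Let $n\geq3$, and suppose that $F^{(1)}$ vanishes to order $j\geq2$, as it does for $j=2$. Taking $k=j$ gives $\Delta P(e_{1})+(n-2)j(j-1)P(e_{1})=0$ for its leading form. Since $e_{1}$ is any unit vector, $P=0$ by Proposition \ref{poly}. So $F^{(1)}$ is flat.

If $n=2$, the recursion gives $B_{k}=B_{k}'D$, where $B_{k}'$ has principal symbol $2(-2\eta_{1})^{k-2}$. Thus $B_{k}'F^{(2)}$ vanishes at $(x_{0},x_{0})$. If $F^{(2)}$ vanishes to order $j\geq0$, taking $k=j+2$ shows that its leading form is zero. So $F^{(2)}$ is flat.

The $\lambda_{s}$ are nonzero, so in both cases Proposition \ref{flat} gives $A=0$.
\end{proof}

\section{Families of spin Dirac operators}

In this section we treat case (C). We use the convention $z\cdot z=-|z|^{2}$ in the Clifford algebra $Cl_{n}$, so that vectors act skew-symmetrically on the real spinor module $\Sigma$. The algebra $\End_{\K}(\Sigma)$ is $Cl_{n}$ if $n\not\equiv3\pmod4$. Otherwise it is one of the two ideals on which the volume element is $\pm1$, and its elements are determined by their odd parts, \cite[I.5]{LM}.

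Since $A$ commutes with $G$, in local spin frames $F(x,y)$ takes values in $\End_{\K}(\Sigma)\subseteq Cl_{n}$. Changes of frame are even, so the odd part $F^{\odd}$ is well defined. We write $\langle\,\cdot\,\rangle_{d}$ for the component of degree $d$ in $Cl_{n}$. The real trace on $\End_{\K}(\Sigma)$ is a positive multiple of $\langle\,\cdot\,\rangle_{0}$. Put
\begin{equation*}
\omega=F\big|_{y=x},\qquad\theta_{b}=\tfrac12(\nabla^{x}_{e_{b}}-\nabla^{y}_{e_{b}})F\big|_{y=x}.
\end{equation*}

Our tests are sections of bundles associated with the frames of $g$. A linear relation required to hold in every orthonormal frame counts as one test, since it says that an equivariant projection of a tensor is zero. The derivative of a section at a zero does not depend on the trivialization. So we may compute it with the identification of \cite{BG} based at the metric under consideration. For a trace-free variation $h$, Clifford multiplication by $e_{b}$ is then constant, while
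\begin{equation}\label{BG}
\begin{gathered}
\dot e_{b}=-\tfrac12h(e_{b}),\qquad\dot\nabla_{z}=\tfrac14\sum_{a\neq c}(\nabla_{a}h)(z,e_{c})\,e_{a}e_{c},\\
\dot D=-\tfrac12\sum h_{ab}\,e_{a}\nabla_{b}-\tfrac14\dv h .
\end{gathered}
\end{equation}
The last operator is $-\frac14\sum(h_{ab}e_{a}\nabla_{b}+\nabla_{b}h_{ab}e_{a})$. Hence the inner product of $A$ and $\rho(h)$ is $-\frac12\int\sum h_{ab}\tr(e_{a}\theta_{b})$. At a rigid pair it follows that, in every orthonormal frame,
\begin{equation}\label{stress}
\langle e_{2}\theta_{3}+e_{3}\theta_{2}\rangle_{0}=0.
\end{equation}

We need only one type of variation. In adapted coordinates, let $k$ be a compactly supported trace-free symmetric tensor with $k(\xi)=0$. Choose a trace-free $k'$ with $ik'(\xi)=-\dv k$, and put $h=\osc(k+\tau^{-1}k')$. Then $\dv h=\osc O(\tau^{-1})$. Extend the frame so that $e_{1}=\xi/|\xi|$. The principal symbol of $R_{s}$ is $i\xi/|\xi|^{2}$, so for every eigenvalue
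\begin{equation}\label{du}
\delta u=\osc\Bigl(\frac{i}{2\tau|\xi|}\sum k_{ab}\,e_{1}e_{a}\nabla_{b}u+O(\tau^{-2})\Bigr).
\end{equation}
The transpose of $e_{1}e_{a}$ is $-e_{1}e_{a}$. Writing braces for the anticommutator, we obtain at $x_{0}$
\begin{align}
\delta\omega&=\frac{i}{2\tau}\osc\sum k_{ab}\bigl(\{e_{1}e_{a},\theta_{b}\}+\tfrac12[e_{1}e_{a},\nabla_{b}\omega]\bigr)+O(\tau^{-2}),\label{domega}\\
\delta\theta_{b}&=\frac{i\tau}{8}\osc\{e_{1}k(e_{b}),\omega\}+O(1).\label{dtheta}
\end{align}
The main term of \eqref{dtheta} comes from $\dot\nabla$. The variations of the spinors and of the frame contribute $O(1)$. The value of $k$ at $x_{0}$ will be one of
\begin{equation*}
k_{+}=e_{2}\otimes e_{2}-e_{3}\otimes e_{3},\qquad k_{\times}=e_{2}\otimes e_{3}+e_{3}\otimes e_{2}.
\end{equation*}

\begin{prop}\label{oddzero}
At a rigid pair, $\omega^{\odd}=0$.
\end{prop}
\begin{proof}
As $\omega$ is symmetric, its odd part has components only in degrees $d\equiv3\pmod4$. We remove them by induction on $d$.

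Take the left side of \eqref{stress} as a test and use \eqref{dtheta} with $k_{+}$. This gives
\begin{equation*}
0=\bigl\langle e_{3}\{e_{1}e_{2},\omega\}-e_{2}\{e_{1}e_{3},\omega\}\bigr\rangle_{0}=4\langle e_{1}e_{2}e_{3}\,\omega\rangle_{0}.
\end{equation*}
The point and the frame are arbitrary, so $\langle\omega\rangle_{3}=0$.

Suppose that $\langle\omega\rangle_{d}=0$ and $d+4\leq n$. Take $\langle\omega\rangle_{d}$ as a test and use \eqref{domega} with $k_{\times}$. Both $\nabla$ and the commutator with $e_{1}e_{a}$ preserve degrees, so the second term there drops out. Renaming $e_{1}$ as $e_{4}$, we find that in every orthonormal frame
\begin{equation*}
\bigl\langle\{e_{4}e_{2},\theta_{3}\}+\{e_{4}e_{3},\theta_{2}\}\bigr\rangle_{d}=0.
\end{equation*}
Take this as the next test, and use \eqref{dtheta} with $k_{+}$. Then
\begin{equation*}
\bigl\langle\{e_{4}e_{3},\{e_{1}e_{2},\omega\}\}-\{e_{4}e_{2},\{e_{1}e_{3},\omega\}\}\bigr\rangle_{d}=0.
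\end{equation*}
Only the monomial $e_{1}e_{2}\cdots e_{d+4}$ of $\omega$ contributes to the coefficient of $e_{5}\cdots e_{d+4}$ here. Each anticommutator then acts as twice the product, and $e_{4}e_{3}e_{1}e_{2}-e_{4}e_{2}e_{1}e_{3}=-2e_{1}e_{2}e_{3}e_{4}$. So the coefficient of that monomial is zero in every frame, and $\langle\omega\rangle_{d+4}=0$.
\end{proof}

\begin{prop}\label{oddflat}
At a rigid pair, $F^{\odd}$ is flat.
\end{prop}
\begin{proof}
Suppose that $F^{\odd}$ vanishes to order $j\geq1$, with leading form $P$. In an orthonormal frame put $P_{b}=P(e_{b},e_{2},\dots,e_{2})$.

The first test is the $(j-1)$-jet of $F^{\odd}$ along the diagonal. Compute $\delta F$ from \eqref{du}, take the odd part, apply $\partial_{2}^{j-1}$ in $x$, and put $x=y=x_{0}$. The operator in the main term of \eqref{du} is even and of first order, so in the coefficient of $\tau^{-1}$ only the $j$th derivatives of $F^{\odd}$ survive. By \eqref{swap} we obtain $\sum k_{ab}\{e_{1}e_{a},P_{b}\}=0$. With $k_{\times}$ and $k_{+}$ this says that, in every orthonormal frame,
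\begin{equation}\label{two}
\{e_{1}e_{3},P_{2}\}+\{e_{1}e_{2},P_{3}\}=0,\qquad\{e_{1}e_{2},P_{2}\}-\{e_{1}e_{3},P_{3}\}=0.
\end{equation}

The left sides of \eqref{two} form the second test. For this purpose we define $P$, at all points of $\cO\times\cS$, as the symmetrized $j$th covariant derivative of $F^{\odd}$ in $x$ on the diagonal. Vary with $k_{+}$. We claim that $\delta P$, evaluated on the fixed vectors $\partial_{2},\partial_{3}$, is $O(\tau^{-1})$. Indeed, $P$ is the $j$th coordinate derivative plus a combination of lower jets with coefficients depending on $g$. The variation of the coordinate derivative in these directions is $O(\tau^{-1})$ by \eqref{du}. The lower jets vanish, and their variations decay rapidly in $\tau$ by Proposition \ref{smoothing} for the first test.

Hence the term of order one comes from the motion of the frame. By \eqref{BG},
\begin{equation*}
\delta(P_{2})=-\tfrac{j}{2}\osc P_{2}+O(\tau^{-1}),\qquad\delta(P_{3})=-\tfrac{j-2}{2}\osc P_{3}+O(\tau^{-1}).
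\end{equation*}
So \eqref{two} also holds with $jP_{2}$ and $(j-2)P_{3}$ in place of $P_{2}$ and $P_{3}$, and its four terms vanish separately. Thus $P_{2}=P(e_{2})$ anticommutes with $e_{1}e_{3}$ and $e_{1}e_{2}$, and therefore commutes with their product $e_{3}e_{2}$. Exchanging $e_{1}$ and $e_{3}$ shows that it also anticommutes with $e_{3}e_{2}$. Hence $P(e_{2})=0$ for every unit vector $e_{2}$. The result follows by induction, starting from Proposition \ref{oddzero}.
\end{proof}

\begin{prop}\label{caseC}
In case \textup{(C)}, $A=0$ for every rigid pair.
\end{prop}
\begin{proof}
By Proposition \ref{flat} it is enough to show that $F$ is flat. If $n\equiv3\pmod4$, this follows because $F$ is determined by $F^{\odd}$. Otherwise the $\lambda_{s}$ are positive. Acting in the first variable, $D$ reverses parity, so $D^{2k}F^{\odd}=\sum\lambda_{s}^{2k}F_{s}^{\odd}$. These kernels are flat and the $\lambda_{s}^{2}$ are distinct. So each $F_{s}^{\odd}$ is flat, and so is the even part $\lambda_{s}^{-1}DF_{s}^{\odd}$ of $F_{s}$.
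\end{proof}

\section{Families of twisted Dirac operators}

We come to case (D). Since $n$ is odd, the odd part of $Cl_{n}\otimes\C$ maps isomorphically onto the endomorphisms of the complex spinor module. Locally, then, we regard $F$ as taking values in $Cl_{n}^{\odd}\otimes_{\R}\End V$. This identification respects multiplication by even elements. We again put $\omega=F|_{y=x}$.

\begin{prop}\label{caseD}
In case \textup{(D)}, $A=0$ for every rigid pair.
\end{prop}
\begin{proof}
A variation of the connection gives $\dot D=\sum e_{a}\otimes b_{a}$, with arbitrary skew-Hermitian $b_{a}$. Orthogonality says that $\tr(\dot D\,\omega)=0$ pointwise, so $\langle\omega\rangle_{1}=0$.

We now use scalar variations $\dot D=i\alpha$, where $\alpha$ is a $1$-form acting by Clifford multiplication. Then $\delta F=-\sum_{s}(R_{s}\,i\alpha F_{s}+F_{s}\,i\alpha R_{s})$, and we extend this formula complex linearly in $\alpha$. Let $\alpha=\osc k$, with $k$ real, $k\perp\xi$ and $k(x_{0})=e_{2}$. Solving $(D-\lambda)w=-i\alpha u$ as in the proof of Proposition \ref{caseB} gives $w=\osc(\tau^{-1}Bu+\tau^{-2}Cu+O(\tau^{-3}))$, where
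\begin{equation*}
B=|\xi|^{-2}\xi k,\qquad C=-i|\xi|^{-2}\xi\,[D,B].
\end{equation*}
The second half of $\delta F$ is the adjoint of the first with $\tau$ replaced by $-\tau$. Hence, up to terms of order $\tau^{-3}$,
\begin{equation}\label{gauge}
\delta F=\osc\bigl(\tau^{-1}BF+\tau^{-2}CF\bigr)+e^{i\tau y^{1}}\bigl(\tau^{-1}FB+\tau^{-2}(CF)^{*}\bigr).
\end{equation}
At $x_{0}$ we have $B=e_{1}e_{2}$. From
\begin{equation}\label{rot}
[e_{1}e_{2},e_{1}]=2e_{2},\qquad[e_{1}e_{2},e_{2}]=-2e_{1}
\end{equation}
we see that the first order part of $C$ there is $2i(e_{1}e_{2}\partial_{1}+\partial_{2})$.

Suppose that $\langle\omega\rangle_{d}=0$ and $d+2\leq n$. With this test, \eqref{gauge} gives $\langle\{e_{1}e_{2},\omega\}\rangle_{d}=0$. The coefficient of $e_{3}\cdots e_{d+2}$ shows that $\langle\omega\rangle_{d+2}=0$. Thus $\omega=0$.

Now let $F$ vanish to order $j\geq1$, with leading form $P$, and take its $(j-1)$-jet as the test. Apply $\partial_{2}^{j-1}$ in $x$ to \eqref{gauge} and put $x=y=x_{0}$. By \eqref{swap}, the coefficient of $\tau^{-2}$ gives
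\begin{equation}\label{last}
[e_{1}e_{2},P(e_{1},e_{2},\dots,e_{2})]+2P(e_{2})=0.
\end{equation}
Since $(e_{1}e_{2})^{2}=-1$, a commutator with $e_{1}e_{2}$ anticommutes with $e_{1}e_{2}$. So $P(e_{2})$ anticommutes with $e_{a}e_{2}$ for all $a\neq2$. The only monomials which do so are $e_{2}$ and the product of the other $n-1$ basis vectors, and the latter is even. Therefore $P(z)=z\otimes\beta(z)$, with $\beta(z)\in\End V$ smooth for $z\neq0$. Differentiating,
\begin{equation*}
jP(e_{1},e_{2},\dots,e_{2})=e_{1}\otimes\beta(e_{2})+e_{2}\otimes\partial_{1}\beta(e_{2}).
\end{equation*}
By \eqref{rot}, the coefficient of $e_{2}$ in \eqref{last} is $(2/j+2)\beta(e_{2})$. Hence $P=0$. So $F$ is flat, and Proposition \ref{flat} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The tests we have used are indexed by the integers $s$, $k$, $j$ and $d$, so each window has countably many. Combine Proposition \ref{reduction} with Propositions \ref{caseA}, \ref{caseB}, \ref{caseC} and \ref{caseD}.
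\end{proof}

\section{Multiplicity and odd K-theory}

In this section we return to the questions of \cite{DK}. Let $M$ be as in (D), let $X$ be a closed connected manifold, and let $V$ be a Hermitian bundle over $X\times M$. A smooth family of unitary connections on the bundles $V|_{\{x\}\times M}$ gives a family $\{D_{x}\}$. Its class in $K^{1}(X)$ does not depend on the connections.

\begin{thm}\label{bounded}
For a residual set of families of connections, $\{D_{x}\}$ is transverse. For such a family the complex multiplicities satisfy
\begin{equation*}
\sum_{\lambda}\bigl(m(D_{x},\lambda)^{2}-1\bigr)\leq\dim X
\end{equation*}
at every $x$, the sum being over all eigenvalues of $D_{x}$.
\end{thm}
\begin{proof}
Cover $X$ by finitely many closed balls over which $V$ is a product. A change of trivialization alters $\dot D$ by a commutator with $D$, which does not affect $\rho$. Restriction to a ball is a continuous affine surjection of Fr\'echet spaces. It is therefore open, and inverse images of residual sets are residual. Now apply Theorem \ref{main} and Corollary \ref{count}, noting that $\dim\Sym_{U(1)}(\C^{m})=m^{2}$.
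\end{proof}

The same argument applies to fiberwise metrics on a bundle of spin manifolds. Thus the bounded multiplicity obtained in \cite[\S5]{DK} by a homotopy of abstract operators can be had here by an arbitrarily small change of the connections.

Douglas and Kaminker ask whether all components of the Chern character can be recovered from the places where eigenvalues meet. The component of degree three is studied in \cite{DK2}. In low dimensions transversality gives an answer, by the standard localization argument (c.f.\ \cite{Cibotaru}). Recall from \cite[\S3]{DK} that if the spectral flow vanishes, the spectrum is enumerated by continuous functions $\cdots\leq\mu_{0}\leq\mu_{1}\leq\cdots$ on $X$.

\begin{cor}
Let $\dim X\leq7$, and let $\{D_{x}\}$ be a transverse family as above with zero spectral flow. Then $C=\{\mu_{0}=\mu_{1}\}$ is a closed submanifold of codimension three. The rank two eigenbundle $\E\to C$ defines a spin$^{c}$ structure on its normal bundle. If $\iota:C\to X$ is the inclusion and $y_{1},y_{2}$ are the Chern roots of $\E$, then, up to a universal sign,
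\begin{equation*}
[\{D_{x}\}]=\iota_{!}(1),\qquad ch(\{D_{x}\})=\iota_{*}\Bigl(\frac{e^{y_{1}}-e^{y_{2}}}{y_{1}-y_{2}}\Bigr).
\end{equation*}
\end{cor}
\begin{proof}
By Theorem \ref{bounded} all multiplicities are at most two. So near $C$ the eigenspaces of $\mu_{0}$ and $\mu_{1}$ span a smooth bundle extending $\E$. The trace-free part $\gamma$ of $D_{x}$ on this bundle vanishes exactly on $C$, and does so transversely. Hence $d\gamma$ identifies the normal bundle with the trace-free Hermitian endomorphisms of $\E$, for which $\E$ is a spinor bundle.

The family $D_{x}-\frac12(\mu_{0}(x)+\mu_{1}(x))$ is homotopic to $\{D_{x}\}$ and invertible off $C$. Near $C$ it is the direct sum of $\gamma$ and an invertible family. On a tubular neighborhood $\gamma$ can be deformed to its linearization, which is Clifford multiplication and represents the Thom class, \cite[App.~C]{LM}. This proves the first formula. The determinant line of the spin$^{c}$ structure is $\det\E$, and the complexified normal bundle has roots $0,\pm(y_{1}-y_{2})$. The second formula is then the Riemann--Roch theorem for $\iota$.
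\end{proof}

\begin{rmk}
Let $X$ be $S^{5}$ or $S^{7}$. Pull back a bundle with nonzero top Chern character by a map $X\times M\to S^{\dim X+n}$ of degree one. By the index theorem for odd families, \cite{APS}, the resulting class is rationally nonzero. By Theorem \ref{bounded} it is represented by Dirac operators of multiplicity at most two. So Theorem 6.4 of the arXiv version of \cite{DK} does not hold for these spheres.
\end{rmk}

\section{Concluding remarks}

We have shown that, for the four classes of operators considered here, geometric variations suffice to put a finite-dimensional family in general position. Some questions which the argument does not settle are listed below.

\begin{itemize}
\item Does Theorem \ref{main} hold for the Neumann, Robin and Steklov problems, and for the Hodge Laplacian on coexact forms? The reduction in Section 2 is general, but the symbol computations would have to be redone.
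\item What happens for compact symmetry groups of positive dimension acting on $M$? Invariant variations can then oscillate only across the orbits.
\item What is the correct statement for Dirac operators on surfaces, and for the kernel in dimensions $n\not\equiv3\pmod4$? In the second case the target of $\rho$ must be changed to take account of the index.
\item Can anything similar be proved for finite-dimensional spaces of geometries, such as polygons or hyperbolic surfaces, where there are no rapidly oscillating variations?
\end{itemize}

\end{document}
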